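\documentclass[11pt, reqno]{article}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\makeatletter
\renewcommand{\subsection}{\@startsection{subsection}{2}{0pt}{-3ex
plus -1ex minus -0.2ex}{-2mm plus -0pt minus
-2pt}{\normalfont\bfseries}} \makeatother
\numberwithin{equation}{subsection}

\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Proj}{Proj}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\M}{\mathscr{M}}
\newcommand{\oo}{\mathcal{O}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sJ}{\mathsf{J}}
\newcommand{\sK}{\mathsf{K}}
\newcommand{\cE}{\mathcal{E}}
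\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\vi}{${\sf (i)}\;$}
\newcommand{\vii}{${\sf (ii)}\;$}
\newcommand{\viii}{${\sf (iii)}\;$}

\begin{document}
\centerline{\Large\textbf{The Koszul property of Hilbert schemes of points}}
\smallskip
\centerline{\Large\textbf{and of quiver varieties}}
\bigskip
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We prove that a Nakajima quiver variety with flat moment map has a Koszul homogeneous coordinate ring, for every positive character. For the Hilbert scheme of the plane, this ring consists of products of alternating polynomials. We show that it, and the Rees algebra of Haiman's ideal, are defined by Pl\"ucker relations. We also prove that the Hilbert scheme of points on any smooth projective surface is projectively normal and Koszul in the Pl\"ucker embedding given by any sufficiently ample line bundle on the surface.
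\end{abstract}

\section{Introduction}
\subsection{Main results.}
Let the symmetric group $S_n$ act on $R=\C[x_1,y_1,\ldots,x_n,y_n]$ by permuting the pairs $(x_s,y_s)$. Denote by $A^0$ the ring of invariants, by $A$ the space of alternating polynomials, and by $A^k$ the span of the $k$-fold products of elements of $A$. Put $J=RA$ and
$$\sA=\bigoplus_{k\ge0}A^k,\qquad \sJ=\bigoplus_{k\ge0}J^k.$$
By work of Haiman \cite{Ha1,Ha2}, $\Proj\sA$ is the Hilbert scheme of $n$ points in $\C^2$, and $\Proj\sJ$ is the isospectral Hilbert scheme. We determine the relations of these two algebras and bound the degrees of all their higher syzygies.

The space $A$ is spanned by the determinants $\Delta(f_1,\ldots,f_n)=\det\big(f_r(x_s,y_s)\big)$, where $f_r\in\C[x,y]$. The {\em Pl\"ucker quadrics} are the formal expressions
\begin{equation}\label{pl}
\sum_{r=0}^n(-1)^r\,\Delta(f_0,\ldots,\widehat{f_r},\ldots,f_n)\cdot\Delta(f_r,e_2,\ldots,e_n),
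\qquad f_r,\,e_s\in\C[x,y].
\end{equation}
They vanish when multiplied out in $R$.

Let $B=\bigoplus_{k\ge0}B_k$ be a commutative graded ring. For a nonnegatively graded $B$-module $M$, put
$$t_i(M)=\sup\{k \;:\; \Tor_i^B(M,B_0)_k\ne0\}.$$
We call $M$ {\em linear} if $t_i(M)\le i$ for all $i$, and we call $B$ {\em Koszul} if the module $B_0=B/B_{>0}$ is linear. When $B_0$ is a field this is the usual definition. A Koszul ring is generated over $B_0$ in degree one, with relations of degree at most two (Lemma \ref{quad}).

\begin{theorem}\label{alt}
\vi The algebras $\sA$ and $\sJ$ are Koszul, and $\sJ$ is a linear $\sA$-module.

\vii The kernels of $\Sym_{A^0}A\to\sA$ and of $\Sym_RJ\to\sJ$ are generated by the Pl\"ucker quadrics.
\end{theorem}

Our second result concerns an arbitrary smooth connected complex projective surface $S$. A line bundle $L$ on $S$ gives a rank $n$ tautological bundle $L^{[n]}$ on the Hilbert scheme $S^{[n]}$, and $H^0(\det L^{[n]})=\wedge^nH^0(L)$. For sufficiently ample $L$, these sections define Grothendieck's embedding of $S^{[n]}$ in the Grassmannian of $n$-dimensional quotients of $H^0(L)$, followed by the Pl\"ucker embedding.

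\begin{theorem}\label{surf}
Fix $S$, $n$ and a very ample line bundle $H$ on $S$. There is an integer $m$ with the following property. If $p\ge1$ and $L_1,\ldots,L_p$ are line bundles such that each $L_s\otimes H^{-m}$ is nef, then the ring
$$\bigoplus_{k\ge0}H^0(S^{[n]},\cL^k),\qquad \cL=\det L_1^{[n]}\otimes\cdots\otimes\det L_p^{[n]},$$
is Koszul. In particular, for every sufficiently ample $L$, the Pl\"ucker embedding of $S^{[n]}$ is projectively normal and its homogeneous ideal is generated by quadrics.
\end{theorem}

Equations that define Hilbert schemes {\em scheme-theoretically} were found by Haiman and Sturmfels \cite{HS}, and equations of degree at most two by Alonso, Brachat and Mourrain \cite{ABM} and by Evain and Roggero \cite{ER}. Those results do not address projective normality, the full homogeneous ideal, or its syzygies. Theorem \ref{surf} also lies outside the range of general theorems on high powers of an ample bundle, such as \cite{Ba}. Indeed, for $n\ge2$ the image of $S^{[n]}$ contains lines, however ample $L$ is; see also Remark \ref{n3}. Our proof does not give an explicit value of $m$.

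\subsection{Reminder from \cite{GG} and \cite{Gi}.}
Put $V=\C^n$ and $\g=\End V$. The {\em almost commuting scheme} $\M\subset\g\times\g\times V\times V^*$ is defined by the matrix equation $[X,Y]+v\phi=0$. Write $\C[\M]^{(k)}$ for the space of functions with $f(gz)=(\det g)^kf(z)$ for all $g\in GL(V)$. We use the following two results, which are \cite[Theorem 1.1.2]{GG} and the main proposition of \cite{Gi}. The case $k=0$ of the second is \cite[Lemma 2.9.2]{GG}.

\begin{theorem}\label{gg}
\vi The scheme $\M$ is a complete intersection of codimension $n^2$.

\vii Restriction to the locus where $X,Y$ are diagonal, $v=(1,\ldots,1)$ and $\phi=0$ is an isomorphism $\bigoplus_{k\ge0}\C[\M]^{(k)}\cong\sA$.
\end{theorem}

In \cite{Gi}, this description is used to prove that $A^k$ is free over $\C[y_1,\ldots,y_n]^{S_n}$. For us, it makes the Koszul property of $\sA$ a special case of a statement about arbitrary quivers.

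\subsection{Semi-invariants of quivers.}\label{quivers}
Let $G=\prod_aGL(V_a)$ be a finite product of general linear groups. A rational representation of $G$ is {\em polynomial} if all coordinates of all its weights are nonnegative. We say that it is {\em of quiver type} if it is a finite direct sum of representations of the form $\Hom(V_a,V_b)$, $V_a$, $V_a^*$ and $\C$. The case $a=b$ is allowed.

Fix a {\em positive} character $\chi=\bigotimes_a(\det V_a)^{\theta_a}$, that is, one with all $\theta_a\ge1$. For a rational $G$-module $M$, put
$$\Gamma(M)=\bigoplus_{k\ge0}(M\otimes\chi^k)^G.$$
This is an exact functor.

\begin{theorem}\label{quiver}
Let $\mu:E\to E'$ be an equivariant polynomial map between representations of quiver type. Suppose that the scheme $\mu^{-1}(0)$ has pure codimension $\dim E'$. Then the ring of semi-invariants $\Gamma(\C[\mu^{-1}(0)])$ is Koszul. For every polynomial representation $U$, the module of covariants $\Gamma(\C[\mu^{-1}(0)]\otimes U)$ is linear over it.
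\end{theorem}

The case $E'=0$ covers framed moduli spaces of representations of any quiver. If $\mu$ is the moment map of a framed double quiver, then $\Proj\Gamma(\C[\mu^{-1}(0)])$ is the quiver variety of \cite{Na}, and the hypothesis is equivalent to the flatness of $\mu$. Crawley-Boevey \cite{CB} gave a numerical criterion for flatness. It holds, for example, for the moduli spaces of framed torsion free sheaves on $\PP^2$ of every rank.

To state the main step in the proof, put $C=\C[E]$. We refer to the usual grading of $C$ as the {\em polynomial degree}, to distinguish it from the grading by $k$.

\begin{proposition}\label{key}
Let $U$ be a nontrivial irreducible polynomial representation of $G$. There is a finite complex of equivariant free $C$-modules of finite rank, graded by polynomial degree,
$$\cdots\to C\otimes U_2\to C\otimes U_1\to C\otimes U_0\to0,$$
with the following properties.

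\vi $U_0$ contains $U$ in polynomial degree $0$, while $U_i$ lies in positive polynomial degrees for $i\ge1$.

\vii For $i\ge1$, the representation $U_i\otimes\chi^{i-1}$ is polynomial.

\viii The functor $\Gamma$ takes the complex to an exact one.
\end{proposition}

\begin{remark}
For $E=V^{\oplus N}$ and $E'=0$, Theorem \ref{quiver} recovers the Koszul property of Grassmannians, cf. \cite{IM}. The complexes in Proposition \ref{key} come from the Kempf--Lascoux--Weyman construction \cite{We}. Similar ones are used to study derived categories of quotients in \cite{DS,SV}. The lemmas of \S\ref{linear} are versions, over a base ring, of standard facts \cite{AE,PP}. The proof of Theorem \ref{surf} combines the method of iterated kernel bundles \cite{Pa} with the McKay correspondence and a theorem of Boixeda Alvarez and Losev \cite{BL}. The assertions about $\sA$ and about quivers use neither \cite{BL} nor the $n!$ theorem.
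\end{remark}

\section{Proof of Proposition \ref{key}}
\subsection{}
Choose a vertex $a$ such that $GL(V_a)$ acts nontrivially on $U$. In this section we write $V=V_a$ and $n=\dim V$. Thus $U=\Sigma^\lambda V\otimes U'$, where $\Sigma^\lambda$ is the Schur functor of a partition with $\lambda_1\ge1$, and $U'$ is a polynomial representation of the other factors of $G$.

Let $\PP$ be the space of hyperplanes in $V$, with its tautological sequence $0\to\cW\to V\otimes\oo\to\cQ\to0$. Let $e$ be an integer and $\nu=(\nu_1\ge\cdots\ge\nu_{n-1})$ a sequence of integers. Bott's theorem says that, for $0\le\ell\le n-1$,
\begin{equation}\label{bott}
H^\ell(\PP,\cQ^e\otimes\Sigma^\nu\cW)=\Sigma^\kappa V,\qquad
\kappa=(\nu_1-1,\ldots,\nu_\ell-1,\;e+\ell,\;\nu_{\ell+1},\ldots,\nu_{n-1}),
\end{equation}
if $\kappa$ is weakly decreasing, and that the group is zero otherwise.

Define a subbundle $\cE_+\subset E\otimes\oo_\PP$ summand by summand. In a summand $V$ take $\cW$. In a summand $\Hom(V_b,V)$ with $b\ne a$ take $\Hom(V_b,\cW)$. In a summand $\End V$ take the endomorphisms preserving $\cW$. Keep all other summands whole. The annihilator of $\cE_+$ is
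\begin{equation}\label{xi}
\xi=\cQ^{-1}\otimes(\cW^{\oplus d}\oplus F),
\end{equation}
where $d$ is the number of summands $\End V$, and $F$ is a sum of copies of $\C$ and of the $V_b$, $b\ne a$.

Put $\bar\lambda=(\lambda_2,\ldots,\lambda_n)$ and $\cV=\cQ^{\lambda_1}\otimes\Sigma^{\bar\lambda}\cW\otimes U'$. By \cite[Theorems 5.1.2 and 5.4.1]{We}, there is an equivariant graded complex $C\otimes U_\bullet$ with
\begin{equation}\label{Ui}
U_i=\bigoplus_{j-\ell=i}H^\ell(\PP,\wedge^j\xi\otimes\cV),\qquad i\in\mathbb{Z},
\end{equation}
whose homology groups are the groups $H^\ell(\PP,\Sym\cE_+^*\otimes\cV)$. The summand indexed by $(j,\ell)$ in \eqref{Ui} has polynomial degree $j$. We check that this complex has the required properties.

\subsection{}
The only summand with $j=0$ is $H^0(\PP,\cV)=U$. This proves ${\sf(i)}$.

By \eqref{xi}, the bundle $\wedge^j\xi\otimes\cV$ is a sum of bundles $\cQ^{\lambda_1-j}\otimes\Sigma^\nu\cW\otimes U''$. Here $\nu$ is a partition obtained from $\bar\lambda$ by adding at most $j$ boxes, and $U''$ is a polynomial representation of the other factors. A nonzero contribution of such a bundle to $U_i$ is $\Sigma^\kappa V\otimes U''$, where
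$$\kappa=(\nu_1-1,\ldots,\nu_\ell-1,\;\lambda_1-i,\;\nu_{\ell+1},\ldots,\nu_{n-1}),\qquad \ell=j-i,$$
and $\kappa$ is weakly decreasing.

Suppose that $i<0$, so that $\ell>j$. Then $\nu_\ell>\lambda_1$, whereas all parts of $\bar\lambda$ are at most $\lambda_1$. So a box was added in each of the first $\ell$ rows, which forces $\ell\le j$. This contradiction shows that $U_i=0$ for $i<0$.

Now let $i\ge1$. The last entry of $\kappa$ is either $\nu_{n-1}\ge0$ or $\lambda_1-i\ge1-i$. In both cases all entries are at least $1-i$, and ${\sf(ii)}$ follows.

Finally, the dual of each summand of $\cE_+$ has a filtration whose quotients are of the form $\cQ^e\otimes\cF$, with $e\in\{0,1\}$ and with $\cF$ a tensor construction in $\cW$ and the $V_b$, $b\ne a$. Hence, for $k\ge0$, each graded piece of $\Sym\cE_+^*\otimes\cV\otimes\chi^k$ is filtered by bundles $\cQ^e\otimes\Sigma^\nu\cW\otimes U''$ with $e\ge\lambda_1\ge1$. For such a bundle, the weight $\kappa$ in \eqref{bott} has the positive entry $e+\ell$. Its cohomology therefore has no $GL(V)$-invariants. Thus $\Gamma$ annihilates the homology of the complex. Since $\Gamma$ is exact, this proves ${\sf(iii)}$.\qed

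\section{Proof of Theorem \ref{quiver}}
\subsection{Linear modules.}\label{linear}
All modules over a graded ring $B$ are assumed to be nonnegatively graded, but not necessarily finitely generated. For $d\ge0$, let $M\langle d\rangle$ be the module with $M\langle d\rangle_k=M_{k+d}$ for $k\ge0$. The long exact sequence of $\Tor$ shows that a resolution $\cdots\to M^1\to M^0\to M\to0$ by arbitrary modules gives
\begin{equation}\label{res}
t_i(M)\le\max_{0\le j\le i}t_{i-j}(M^j).
\end{equation}

\begin{lemma}\label{shift}
Suppose that $t_j(B\langle1\rangle)\le j$ for all $j<i$. Then the following hold for all $j\le i$.

\vi If $N$ is concentrated in degree $0$, then $t_j(N)\le j$.

\vii If $t_j(M\langle d\rangle)\le j$, then $t_j(M)\le j+d$.

\noindent In particular, $B$ is Koszul if $B\langle1\rangle$ is linear. If $B$ is Koszul, then ${\sf(i)}$ and ${\sf(ii)}$ hold for all $j$.
\end{lemma}

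\begin{proof}
By the sequence $0\to B_{>0}\to B\to B_0\to0$, the hypothesis is equivalent to $t_j(B_0)\le j$ for all $j\le i$. Write $N$ as the quotient of a free $B_0$-module by a submodule $N'$. Then $t_j(N)\le\max(j,t_{j-1}(N'))$, and ${\sf(i)}$ follows by induction on $j$. For ${\sf(ii)}$, observe that $M/M_{\ge d}$ is filtered by modules concentrated in single degrees less than $d$.
\end{proof}

\begin{lemma}\label{class}
Let $\mathscr C$ be a class of $B$-modules that contains $B\langle1\rangle$. Suppose that every $M\in\mathscr C$ fits into an exact sequence $0\to K\to F\to M\to0$, with $F$ free on generators of degree $0$ and with $K\langle1\rangle\in\mathscr C$. Then $B$ is Koszul and all modules in $\mathscr C$ are linear.
\end{lemma}

\begin{proof}
We prove by induction on $i$ that $t_i(M)\le i$ for all $M\in\mathscr C$. This is clear for $i=0$. For $i>0$ we have $t_i(M)\le t_{i-1}(K)\le i$, by Lemma \ref{shift}${\sf(ii)}$.
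\end{proof}

\begin{lemma}\label{change}
Let $B\to B'$ be a homomorphism of graded rings. Suppose that $B$ is Koszul and that $B'$ is linear over $B$. Then $B'$ is Koszul, and every $B'$-module that is linear over $B$ is linear over $B'$.
\end{lemma}

\begin{proof}
In this proof the numbers $t_i$ are taken over $B$. Let $\mathscr C$ be the class of $B'$-modules that are linear over $B$. Suppose that a $B'$-module $K$ has $t_i(K)\le i+1$ for all $i$. Then
$$t_i(K_{>0})\le\max\big(t_i(K),\,t_{i+1}(K/K_{>0})\big)\le i+1,$$
so $K\langle1\rangle\in\mathscr C$. This applies to $K=B'$. Any $M\in\mathscr C$ is generated in degree $0$, and it also applies to the kernel of a surjection onto $M$ from a sum of copies of $B'$. Now use Lemma \ref{class}.
\end{proof}

\begin{lemma}\label{quad}
If $B$ is Koszul, then $\Sym_{B_0}B_1\to B$ is surjective and its kernel is generated in degree $2$.
\end{lemma}

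\begin{proof}
Since $\Tor_1^B(B_0,B_0)=B_{>0}/B_{>0}^2$, we can write $B=F/I$, where $F$ is a polynomial ring over $B_0$ on generators of degree $1$. Tensor the sequence of $B$-modules $0\to I/IF_{>0}\to F_{>0}/IF_{>0}\to B_{>0}\to0$ with $B_0$. This gives an exact sequence
$$\Tor_2^B(B_0,B_0)\to I/IF_{>0}\to F_{>0}/F_{>0}^2.$$
Hence $I$ is generated in degrees at most $2$.
\end{proof}

\subsection{The case $E'=0$.}
Put $B=\Gamma(C)$ and $M(U)=\Gamma(C\otimes U)$. Then $M(U)\langle d\rangle=M(U\otimes\chi^d)$; in particular $B\langle1\rangle=M(\chi)$. We prove by induction on $i$ that $t_i(M(U))\le i$ for all polynomial $U$.

Fix $i$, and let $T(U)$ be the part of $\Tor_i^B(M(U),B_0)$ in degrees $k>i$. This space is also graded by polynomial degree. If $U$ is placed in polynomial degree $0$, then $T(U)$ lies in nonnegative polynomial degrees.

Suppose that $T(U)\ne0$ for some irreducible polynomial $U$. Among all such $U$, choose one for which the lowest polynomial degree $e$ occurring in $T(U)$ is as small as possible. Since $M(\C)=B$ is free, $U$ is nontrivial. Proposition \ref{key} gives an exact sequence
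$$\cdots\to M(U_2)\to M(U_1)\to M(U_0)\to0.$$
Let $K$ be the kernel of $M(U_1)\to M(U_0)$. The representation $U_{j+2}\otimes\chi^{j+1}$ is polynomial. So the induction hypothesis, Lemma \ref{shift}${\sf(ii)}$ and \eqref{res} give, for $i>0$,
$$t_{i-1}(K)\le\max_{0\le j\le i-1}t_{i-1-j}\big(M(U_{j+2})\big)\le i.$$
It follows that $T(U_1)\to T(U_0)$ is surjective. For $i=0$ this is true by right exactness.

Now $U_1$ is a polynomial representation lying in positive polynomial degrees. By the choice of $e$, the space $T(U_1)$ lies in polynomial degrees greater than $e$. But $T(U_0)$ contains $T(U)$, which is nonzero in polynomial degree $e$. This contradiction completes the induction. Thus all $M(U)$ are linear, and $B$ is Koszul by Lemma \ref{shift}. The same lemma gives, for any representation $U$,
\begin{equation}\label{depth}
t_i(M(U))\le i+d\qquad\text{if $d\ge0$ and $U\otimes\chi^d$ is polynomial.}
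\end{equation}

\subsection{Complete intersections.}
By the hypothesis on $\mu$, the Koszul complex $C\otimes\wedge^\bullet E'^*$ is a resolution of $\C[\mu^{-1}(0)]$. Hence, for polynomial $U$, the module $\Gamma(\C[\mu^{-1}(0)]\otimes U)$ has a resolution with $j$-th term $M(\wedge^jE'^*\otimes U)$.

All coordinates of all weights of $E'^*$ are at least $-1$, so $\wedge^jE'^*\otimes U\otimes\chi^j$ is polynomial. By \eqref{res} and \eqref{depth}, the module $\Gamma(\C[\mu^{-1}(0)]\otimes U)$ is linear over $B$. The theorem follows from Lemma \ref{change}.\qed

\section{Proof of Theorem \ref{surf}}
\subsection{The Procesi bundle.}
In this section $S$ is either a smooth projective surface or $\C^2$; the second case is needed for the algebra $\sJ$. Sheaves are coherent in the first case and quasi-coherent in the second, and complexes are bounded.

Let $\widetilde S$ be the reduced fiber product of $S^{[n]}$ and $S^n$ over the symmetric power, with projections $\rho:\widetilde S\to S^{[n]}$ and $\pi:\widetilde S\to S^n$. Put
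$$\cP=\rho_*\oo,\qquad\delta=\det\oo_S^{[n]},\qquad\Phi=R\pi_*\,\rho^*,\qquad\Psi=\rho_*\,L\pi^*.$$
For a line bundle $L$ on $S$ one has $\rho^*\det L^{[n]}=\rho^*\delta\otimes\pi^*L^{\boxtimes n}$. We use the following results.

\begin{theorem}\label{procesi}
\vi {\rm(\cite{Ha2,Ha3,BKR}; see \cite{Sc} for general $S$.)} The variety $\widetilde S$ is normal and Gorenstein, $\rho$ is finite and flat, and $R\pi_*\oo=\oo$. The functor $\Phi$ is an equivalence between the derived category of $S^{[n]}$ and the $S_n$-equivariant derived category of $S^n$.

\vii {\rm(\cite[\S\S3, 7]{BL}.)} For $S=\C^2$, the bundle $\cP\otimes\cP$ has no higher cohomology, and the multiplication map $R\otimes_\C R\to H^0(\cP\otimes\cP)$ is surjective.
\end{theorem}

Since $\cP\cong\cP^*\otimes\delta$, the space $H^0(\cP\otimes\cP)$ is the bimodule called $B_1$ in \cite{BL}. The surjectivity is equivalent to the statement that the second copy of $S_n$ acts trivially on $H^0(\cP\otimes\cP)\otimes_R\C$. Indeed, by symmetry both copies then act trivially on the space of minimal bimodule generators, which is therefore spanned by $1$.

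We draw two consequences. First, the relative dualizing sheaf of $\pi$ is $\rho^*\delta^{-1}$. It suffices to check this outside codimension two, where $\pi$ is the blow-up of a smooth center of codimension two and $\rho^*\delta^{-1}$ is the line bundle of the exceptional divisor. The inverse of $\Phi$ is its right adjoint, so it sends $\cG$ to the $S_n$-invariants in $\Psi(\cG)\otimes\delta^{-1}$. Therefore, for any complex $\cF$,
\begin{equation}\label{summand}
\cF\otimes\delta\ \text{ is a direct summand of }\ \Psi\Phi(\cF).
\end{equation}
This holds in the quasi-coherent setting as well, since both functors commute with direct sums.

Second, let $\sK$ be the Fourier--Mukai functor on $S^{[n]}$ whose kernel is the ideal sheaf of the diagonal. It fits into a triangle $\sK(\cF)\to R\Gamma(\cF)\otimes_\C\oo\to\cF$. For a sheaf $\cE$ on $S^n\times S^n$, write $\cE*\cG=Rp_{2*}(\cE\otimes^Lp_1^*\cG)$.

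\begin{lemma}\label{kernels}
There is a closed subscheme $Z\subset S^n\times S^n$ such that
$$\Phi\Psi(\cG)\cong\oo_Z*\cG\qquad\text{and}\qquad\Phi\,\sK\,\Psi(\cG)\cong\cI_Z*\cG.$$
\end{lemma}

\begin{proof}
The two kernels are obtained by applying $R(\pi\times\pi)_*(\rho\times\rho)^*$ to the structure sheaf and to the ideal sheaf of the diagonal. This functor takes $\oo$ to $\oo$. So we must show that
$$R(\pi\times\pi)_*\,\oo_{\widetilde S\times_{S^{[n]}}\widetilde S}$$
is a sheaf, and that the natural map from $\oo_{S^n\times S^n}$ to it is surjective. For $S=\C^2$ this is Theorem \ref{procesi}${\sf(ii)}$. In general, the assertion is local over the symmetric power in the analytic topology. It follows because every finite subset of $S$ has a neighborhood biholomorphic to an open subset of $\C^2$.
\end{proof}

\subsection{A uniform regularity bound.}
Let $S$ be projective and put $\cH=H^{\boxtimes n}$. Choose $c\ge1$ such that $\oo_{S^n}$ is $c$-regular with respect to $\cH$, in the sense of Castelnuovo and Mumford. By Fujita's theorem \cite[Theorem 1.4.35]{La}, there is $m_0\ge0$ such that the sheaves
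$$\cH^{m_0},\qquad\oo_Z\otimes(\cH\boxtimes\cH)^{m_0},\qquad\cI_Z\otimes(\cH\boxtimes\cH)^{m_0}$$
have no higher cohomology after tensoring with any nef line bundle. Set
$$r=m_0+4nc,\qquad m=m_0+r+4n.$$
Call a line bundle $L$ on $S$ {\em admissible} if $L\otimes H^{-m}$ is nef. Call a complex $\cG$ on $S^n$ {\em regular} if
$$\mathbb H^i(S^n,\cG\otimes\cH^{-r-j})=0\qquad\text{whenever $i>0$ and $j\le i$.}$$

For $S=\C^2$, we call the trivial line bundle admissible, and we call a complex regular if it has no cohomology sheaves in positive degrees.

In both cases, a direct summand of a regular complex is regular. A regular complex has neither hypercohomology nor cohomology sheaves in positive degrees. In the projective case one sees this by taking $j=-r$ and $j\ll0$, respectively.

\begin{lemma}\label{uniform}
Let $L$ be admissible. Then $L^{\boxtimes n}$ is regular. If $\cG$ is a regular sheaf and $\cE$ is either $\oo_Z$ or $\cI_Z$, then $(\cE*\cG)\otimes L^{\boxtimes n}$ is regular.
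\end{lemma}

\begin{proof}
For $S=\C^2$ this holds because $p_2$ is affine. Let $S$ be projective. For $j\le4n$, the line bundle $N_j=L^{\boxtimes n}\otimes\cH^{-r-j}$ is the product of $\cH^{m_0}$ and a nef bundle. This proves the first assertion.

Let $\cG'$ be any $0$-regular sheaf. It is globally generated, and the map $H^0(\cG')\otimes H^0(\cH^{c-1})\to H^0(\cG'\otimes\cH^{c-1})$ is surjective \cite[\S1.8]{La}. The long exact sequence then shows that the kernel of $H^0(\cG')\otimes\oo\to\cG'$ is $c$-regular. Starting from $\cG'=\cG\otimes\cH^{-r}$ and iterating, we obtain a resolution of $\cG$ whose $s$-th term is a sum of copies of $\cH^{r-cs}$.

It now suffices to show that
$$H^{i+s}\big(S^n\times S^n,\ \cE\otimes(\cH^{r-cs}\boxtimes N_j)\big)=0\qquad\text{for $i>0$, $s\ge0$, $j\le i$.}$$
If $i+s>4n$, this holds for reasons of dimension. Otherwise $r-cs\ge m_0$ and $j\le4n$, and it holds by the choice of $m_0$.
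\end{proof}

\subsection{}\label{end}
Let $\mathscr D$ be the class of sheaves $\cF$ on $S^{[n]}$ such that $\Phi(\cF\otimes\delta^{-1})$ is regular.

\begin{lemma}\label{D}
Let $L$ be admissible. Then $\det L^{[n]}\in\mathscr D$, and every $\cF\in\mathscr D$ has the following properties.

\vi $\cF$ has no higher cohomology.

\vii $\cF\otimes\det L^{[n]}\in\mathscr D$.

\viii The map $H^0(\cF)\otimes_\C\oo\to\cF$ is surjective, and its kernel $\cF'$ satisfies $\cF'\otimes\det L^{[n]}\in\mathscr D$.
\end{lemma}

\begin{proof}
By the projection formula,
\begin{equation}\label{twist}
\Phi(-\otimes\det L^{[n]}\otimes\delta^{-1})=\Phi(-)\otimes L^{\boxtimes n}.
\end{equation}
Since $\Phi(\oo)=\oo$, Lemma \ref{uniform} gives $\det L^{[n]}\in\mathscr D$.

Let $\cF\in\mathscr D$. The complex $\cG=\Phi(\cF\otimes\delta^{-1})$ lies in nonnegative degrees and is regular, so it is a regular sheaf. By \eqref{summand}, $\cF$ is a direct summand of $\Psi(\cG)$. As $R\Gamma(\Psi(\cG))=R\Gamma(\cG)$, we get ${\sf(i)}$.

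By Lemma \ref{kernels}, the complexes $\Phi(\cF)$ and $\Phi\sK(\cF)$ are direct summands of $\oo_Z*\cG$ and $\cI_Z*\cG$. By Lemma \ref{uniform}, both become regular after tensoring with $L^{\boxtimes n}$. For the first complex, this and \eqref{twist} give ${\sf(ii)}$.

For the second, we see that $\Phi\sK(\cF)$ has no cohomology sheaves in positive degrees. The functor $\Psi$ is right exact, so by \eqref{summand} the same is true of $\sK(\cF)$. But by ${\sf(i)}$, $\sK(\cF)$ is the complex $H^0(\cF)\otimes_\C\oo\to\cF$, placed in degrees $0$ and $1$. Hence this map is surjective and $\sK(\cF)=\cF'$. Now \eqref{twist} gives ${\sf(iii)}$.
\end{proof}

Let $\cL=\det L_1^{[n]}\otimes\cdots\otimes\det L_p^{[n]}$, with all $L_s$ admissible. By ${\sf(ii)}$, Lemma \ref{D} remains true with $\cL$ in place of $\det L^{[n]}$. Put
$$\Gamma_*(\cF)=\bigoplus_{k\ge0}H^0(\cF\otimes\cL^k),\qquad B=\Gamma_*(\oo).$$
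For $\cF\in\mathscr D$, consider the sequence
$$0\to\Gamma_*(\cF')\to H^0(\cF)\otimes_\C B\to\Gamma_*(\cF)\to0.$$
It is clearly exact in degree $0$. It is exact in each degree $k\ge1$ because $\cF'\otimes\cL^k$ belongs to $\mathscr D$, and so has no $H^1$. Furthermore, $\Gamma_*(\cF')\langle1\rangle=\Gamma_*(\cF'\otimes\cL)$ and $B\langle1\rangle=\Gamma_*(\cL)$.

Thus Lemma \ref{class} applies to the class of modules $\Gamma_*(\cF)$, $\cF\in\mathscr D$. We conclude that these modules are linear and that $B$ is Koszul. This proves the theorem.\qed

\begin{remark}\label{n3}
For $n\ge12$, the Pl\"ucker embedding fails Green's property $N_3$ for all sufficiently ample $L$. Let $\mathfrak m$ be the ideal of a point of $S$. The ideals of colength $12$ between $\mathfrak m^5$ and $\mathfrak m^4$, together with $n-12$ further fixed points, form a sub-Grassmannian $Gr(2,5)\subset S^{[n]}$. It is the intersection of $S^{[n]}$ with a linear space $\PP^9$. A general $\PP^3$ in this space meets $S^{[n]}$ in five points, which is incompatible with $N_3$ by \cite[Theorem 1.1]{EGHP}.
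\end{remark}

\section{Proof of Theorem \ref{alt}}
\subsection{The Koszul property.}
The algebra $\sA$ is Koszul by Theorems \ref{gg} and \ref{quiver}.

For $\sJ$, apply \S\ref{end} with $S=\C^2$ and $\cL=\delta$. Here $\rho^*\delta$ is the ideal sheaf $J\oo_{\widetilde S}$, and $H^0(\delta^k)=A^k$, see \cite{Ha2}. The functor $\Phi^{-1}$ takes the equivariant sheaf $\oo\otimes\C S_n$ to $\cP\otimes\delta^{-1}$, so $\cP\in\mathscr D$. Hence $\Gamma_*(\cP)$ is a linear $\sA$-module. In particular it is generated by $H^0(\cP)=R$, so it equals $\sJ$. By Lemma \ref{change}, the algebra $\sJ$ is Koszul. This proves ${\sf(i)}$.

\subsection{The relations of $\sA$.}
Let $C=\C[\g\times\g\times V]$, $\chi=\det V$ and $B=\Gamma(C)$. The isomorphism of Theorem \ref{gg}${\sf(ii)}$ factors through the quotient by the coordinates of $\phi$. So $\sA=\Gamma(C/I)$, where $I$ is generated by the entries of $[X,Y]$. The kernel of $B\to\sA$ is a quotient of $\Gamma(C\otimes\g^*)$, so it is generated in degrees at most $1$, by \eqref{depth}. It follows that the kernel of $\Sym_{A^0}A\to\sA$ is the image of the kernel of $\Sym_{B_0}B_1\to B$. By Lemma \ref{quad}, we only need to find the latter in degree $2$. We do so by polarization, as in \cite{Pr}.

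By the first fundamental theorem of invariant theory, $B_0$ is generated by traces of words in $X,Y$. The $B_0$-module $B_1$ is generated by the determinants $\psi(f_1,\ldots,f_n)=\det(f_1v,\ldots,f_nv)$, where the $f_r$ are words.

Fix a bidegree in $X,Y$, and a list $Z_1,\ldots,Z_N$ of letters $X,Y$ of that bidegree. Put $q=2n+N$. We consider $q$ {\em sources}, namely $2n$ copies of $v$ and the outputs of the $Z_s$. We also consider $q$ {\em slots}, namely the $2n$ arguments of two determinants and the inputs of the $Z_s$. A bijection $w$ from sources to slots arranges the letters into cycles, and into paths from the copies of $v$ to the determinants. Reading cycles as traces and paths as words, we get an element $[w]\in\Sym^2_{B_0}B_1$. After numbering sources and slots, this defines a surjective linear map $z\mapsto[z]$ from $\C S_q$ to the given bidegree of $\Sym^2_{B_0}B_1$. Left multiplication in $\C S_q$ permutes the slots.

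Let $\alpha,\alpha'\in\C S_q$ be the idempotents that antisymmetrize the slots of the first and of the second determinant. For a slot $b$ outside the first determinant, let $\alpha_b$ be the idempotent that antisymmetrizes $b$ together with the $n$ slots of the first determinant.

\begin{lemma}\label{sft}
In the given bidegree, the kernel of $\Sym^2_{B_0}B_1\to B_2$ is contained in the span of the elements $[\alpha_bw]$, $w\in S_q$.
\end{lemma}

\begin{proof}
Suppose that $[z]$ maps to zero. Without changing $[z]$, we may average $z$ over relabelings of the copies of $v$ and of equal letters, and we may assume that $z=\alpha\alpha'z$. By polarization, the multilinear function of $2n$ vectors and $N$ matrices defined by $z$ vanishes. Taking the matrices to have rank one, we see that $z$ acts by zero on $V^{\otimes q}$. By Schur--Weyl duality, $z$ lies in a sum of irreducible left ideals $W_\lambda$ indexed by partitions with more than $n$ rows. It therefore suffices to show that $\sum_b\alpha_b$ is invertible on $\alpha W_\lambda$ for such $\lambda$.

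On this space, $(n+1)\alpha_b=1-\Omega_b$, where $\Omega_b$ is the sum of the transpositions of $b$ with the slots of the first determinant. Under $S_{q-n}$, the space $\alpha W_\lambda$ is the sum of the $W_\nu$ such that $\lambda/\nu$ is a vertical strip of size $n$. Let $p_1<\cdots<p_n$ be the rows of this strip. The sum of all transpositions in a symmetric group acts on an irreducible representation by the sum of the contents of its diagram. Hence $\sum_b(1-\Omega_b)$ acts on $W_\nu$ by the scalar
$$|\nu|-\sum_{s=1}^n\nu_{p_s}+\sum_{s=1}^n(p_s-s).$$
This vanishes only if $p_s=s$ for all $s$ and $\nu$ has at most $n$ rows. In that case $\lambda$ would have $n$ rows.
\end{proof}

To compute $[\alpha_bw]$, follow the diagram of $w$ forward from the slot $b$. There are two cases.

Suppose that we come to one of the $n+1$ antisymmetrized slots. Then no path ending in the second determinant is affected by $\alpha_b$. So $[\alpha_bw]$ is the product of that determinant and an element of $B_1$. The latter is zero, since it involves antisymmetrization over $n+1$ copies of $V$.

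Otherwise we come to a slot of the second determinant, after passing through a word $g$, possibly empty. Then $[\alpha_bw]$ is a $B_0$-multiple of an element whose image in $\Sym^2_{A^0}A$ has the form
\begin{equation}\label{plg}
\sum_{r=0}^n(-1)^r\,\Delta(f_0,\ldots,\widehat{f_r},\ldots,f_n)\cdot\Delta(gf_r,e_2,\ldots,e_n).
\end{equation}
Put $p_g=\sum_sg(x_s,y_s)\in A^0$. In $A$ we have the identity
$$\Delta(gf,e_2,\ldots,e_n)=p_g\,\Delta(f,e_2,\ldots,e_n)-\sum_{s=2}^n\Delta(f,e_2,\ldots,ge_s,\ldots,e_n).$$
It expresses \eqref{plg} as an $A^0$-linear combination of the quadrics \eqref{pl}. This proves ${\sf(ii)}$ for $\sA$.

\subsection{The relations of $\sJ$.}
Let $\sJ'$ be the quotient of $\Sym_RJ$ by the Pl\"ucker quadrics, and let $K$ be the kernel of $\sJ'\to\sJ$. The presentation of $\sA$ just obtained makes $\sJ'$ an $\sA$-algebra. Since $J=RA$, it is generated as an $\sA$-module by its part of degree $0$. As $\sJ$ is linear over $\sA$, we get
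$$t_0(K)\le\max\big(t_0(\sJ'),\,t_1(\sJ)\big)\le1.$$
So $K$ is generated in degrees at most $1$. But $K_0=K_1=0$, hence $K=0$.\qed

\end{document}
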